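\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[Strong central limit theorem]{A strong central limit theorem with complex parameter for all uniformly convex random surfaces}
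\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two dimensional lattice field with action $V(\na\phi)$, assuming only that $V''$ lies between two positive constants $\la$ and $\La$. Let $X=\phi(0)-\phi(x)$. Conlon and Spencer bounded the third derivative of $\log\av{e^{\mu X}}$, uniformly in $x$ and in real $\mu$, when $\la/\La>1/2$ and $V'''$ is bounded. We remove both conditions. We then prove that for all complex $\mu$ the quantity $e^{-\mu^2\av{X^2}/2}\av{e^{\mu X}}$ converges at a polynomial rate, as $|x|\to\infty$, to an entire function. For the lattice dipole gas with activity $0\le a<1$ this yields the exact power law for charge correlations at every charge, and answers a question of Spencer for this sign of the activity. The proofs combine a Helffer-Sj\"ostrand formula in the gradient variables with a conditioning which makes different scales independent.
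\end{abstract}

\maketitle

\section{Introduction.}
The random surfaces in this paper are built from a $C^2$ potential $V:\R^2\to\R$ satisfying
\be\label{A1}
\la I\le V''(z)\le \La I,\qquad z\in\R^2,
\ee
where $\la>0$. No symmetry of $V$ is assumed. Let $Q=(\Z/L\Z)^2$, write $\na_j\phi(y)=\phi(y+\mathbf{e}_j)-\phi(y)$, and let $\na^*$ be the adjoint of $\na$. For $m>0$ let $P_{Q,m}$ be the probability measure proportional to
\be\label{B1}
\exp\Big[-\sum_{y\in Q}\big\{V(\na\phi(y))+\tfrac12m^2\phi(y)^2\big\}\Big]\prod_{y\in Q}d\phi(y).
\ee
When $m=0$ this formula defines a measure $P_Q$ on the space $E_Q$ of gradient fields $\om=\na\phi$. Here $\om$ has mean zero, and the Brascamp-Lieb inequality \cite{bl} gives
\be\label{C1}
\av{e^{(h,\om)}}\le \exp\big[\|h\|_2^2/2\la\big].
\ee
Hence the $P_Q$ have weak limit points as $L\to\infty$, and exponential moments converge along with the measures. We fix a limit point $P$. Its uniqueness, for which see \cite{fs}, will not be needed. With $\av{\cdot}$ the expectation for $P$, set
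\[
X=\phi(0)-\phi(x),\qquad \sigma^2(x)=\av{X^2},\qquad g(x,\mu)=\log\av{e^{\mu X}}.
\]
Positive constants $C,\al$ depend only on $\la,\La$, and $C_K$ depends also on $K$.

Conlon and Spencer \cite{cs} proved that $|\pa^3g/\pa\mu^3|\le CM$ for real $\mu$, provided that $\la/\La>1/2$ and $M=\|V'''\|_\infty$ is finite. Our first result is that neither proviso is needed.

\begin{theorem}\label{T1}
If $V$ satisfies \eqref{A1}, then
\be\label{D1}
\Big|\frac{\pa^3g(x,\mu)}{\pa\mu^3}\Big|\le C\min\{1,M\},\qquad x\in\Z^2,\ \mu\in\R,
\ee
where $M=\infty$ if $V$ is not $C^3$. The same bound holds for $P_{Q,m}$, uniformly in $Q$ and $m\ge0$.
\end{theorem}

The results on dimers which motivated \cite{cs} concern imaginary $\mu$. In that case $\av{e^{\mu X}}$ is small because of cancellation, which \eqref{D1} does not detect. Our main result covers the whole complex plane and identifies the limit.

\begin{theorem}\label{T2}
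Let $V$ satisfy \eqref{A1}. There are a symmetric matrix $\ba$ with $\la I\le\ba\le\La I$, a constant $c_0$, and an entire function $Z$, positive on $\R$ with $Z(0)=1$, such that the following holds. Put $\kappa=1/(2\pi\sqrt{\det\ba})$ and $|x|_\ba=(x\cdot\ba^{-1}x)^{1/2}$. Then for $x\neq0$, $K\ge2$ and $\mu\in\C$ with $|\mu|\le K$,
\begin{gather}
\big|\sigma^2(x)-2\kappa\log|x|_\ba-c_0\big|\le C|x|^{-\al},\label{E1}\\
\big|e^{-\mu^2\sigma^2(x)/2}\av{e^{\mu X}}-Z(\mu)Z(-\mu)\big|\le C_K|x|^{-\al}.\label{F1}
\end{gather}
More generally, let $n\le K$ and $D\ge1$, and let $x_1,\dots,x_n$ have mutual distances in $[D,KD]$. If $\mu_j\in\C$ satisfy $|\mu_j|\le K$ and $\sum_j\mu_j=0$, then
\be\label{G1}
\Big|\exp\Big[\frac12\sum_{i<j}\mu_i\mu_j\sigma^2(x_i-x_j)\Big]\big\langle e^{\sum_j\mu_j\phi(x_j)}\big\rangle-\prod_jZ(\mu_j)\Big|\le C_KD^{-\al}.
\ee
\end{theorem}

\smallskip
\noindent\textbf{Remark:} In the terminology of \cite{jkn}, \eqref{F1} is mod-Gaussian convergence on $\C$. By Cauchy's estimates every cumulant of $X$ of order at least three converges at rate $|x|^{-\al}$, and the odd ones converge to zero. Thus the decay of the third moment in \cite[Theorem 1.2]{cs} extends to all odd cumulants and all $V$. On the imaginary axis we obtain, for every real $t$,
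\be\label{H1}
\av{e^{itX}}=|x|_\ba^{-\kappa t^2}\Big[e^{-c_0t^2/2}|Z(it)|^2+O(|x|^{-\al})\Big].
\ee
The leading coefficient can vanish only on a discrete set of $t$. For dipole gases this set is empty.

\begin{theorem}\label{T3}
Suppose in addition that $\exp[c|z|^2/2-V(z)]$ is a positive definite function for some $c>0$. Then $Z(it)\ne0$ for all $t\in\R$. In particular, if
\be\label{I1}
V(z)=|z|^2/2-a(\cos z_1+\cos z_2),\qquad 0\le a<1,
\ee
then for every real $t$ the product $|x|^{\kappa t^2}\av{e^{itX}}$ has a finite positive limit as $|x|\to\infty$.
\end{theorem}

\smallskip
\noindent\textbf{Relation to earlier work:} Gaussian behavior of macroscopic averages goes back to Naddaf and Spencer \cite{ns}, and rates of convergence were obtained in \cite{aw,wu}. Conlon and Fahim \cite[Theorem 1.3]{cf} proved pointwise covariance asymptotics of the type \eqref{E1} when $V''$ is diagonal and $V'''$ is bounded. Armstrong and Dario \cite{ad} showed that the surface tension can be smoother than $V$, and \eqref{D1} is a related effect.

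For imaginary $\mu$, Fr\"ohlich and Spencer \cite{frs} gave upper and lower power law bounds in dipole gases, with exponents which do not match. The closest result to \eqref{H1} is due to Wu \cite{wu}, who treats $\phi(0)$ in a box of side $N$, for even nearest neighbor potentials with Lipschitz second derivative. He finds the asymptotics of the characteristic function for $t=o((\log N)^{-1/4})$, and indicates that his method could reach small fixed $t$. He also records Spencer's question: does the power law hold at $t=\pi$ for \eqref{I1} with $|a|<1$? Theorem \ref{T3} gives a positive answer for $a\ge0$. For $a<0$, formula \eqref{H1} reduces the question to whether $Z(i\pi)\neq0$, which we prove only for small $|a|$. We do not know whether $Z$ can have imaginary zeros for general $V$.

\medskip
\noindent\textbf{Idea of Proof:} Following \cite{cs}, we express the third cumulant by two applications of the Helffer-Sj\"ostrand formula \cite{hs}. We differentiate, however, with respect to the Euclidean structure of $\om$ rather than that of $\phi$. The Hessian of the action becomes $\Pi V''\Pi$, where $\Pi$ projects onto gradients. The perturbation argument of Meyers \cite{me} then applies in $\ell^p$ for some $p>2$, whatever the value of $\la/\La$. This is enough because the gradient of the Green's function lies in $\ell^p$. One more integration by parts eliminates $V'''$.

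For complex $\mu$ we surround each charge by dyadic annuli whose boundaries are equipotentials for $\ba$, and we condition on the gradient along these boundaries. The height jumps across the annuli become exactly independent, and the jump at scale $R$ is Gaussian up to a power of $1/R$. Their characteristic functions multiply, so the errors are relative errors and are summable. In electrical language the conditioning short circuits the boundaries. As they are equipotentials, only a bounded amount of variance is lost. Other decompositions into annuli, based on Miller's approximate coupling \cite{mi}, appear in \cite{bw,wu,swz}.

The cumulant estimates are proved in \S2 for an abstract class of subspaces, and \S3 shows that the subspaces we need belong to this class. In \S4 we construct $\ba$, combining the Meyers and Poincar\'e inequalities in the spirit of \cite{cf}. The conditioning argument and the proofs of the theorems are in \S5.

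\section{The $\ell^p$ Theory}
After rescaling $\phi$ we may take $\La=1$. On the torus we also assume that $V$ is smooth, with bounded derivatives of every order $\ge2$. Mollification preserves \eqref{A1}, does not increase $M$, and at fixed $Q$ changes \eqref{B1} arbitrarily little in total variation. No constant below depends on the mollification, so it can be removed as $L\to\infty$ without changing $P$. We write $M_0=\min\{1,M\}$.

Let $\cH=\ell^2(Q,\R^2)$. An exponent $p\in(2,3]$ will be fixed in \S3, and $\ga=1-2/p$. A subspace $E\subset\cH$, with orthogonal projection $\Pi$, is called \emph{admissible} if
\begin{itemize}
\item[(a)] the norm of $\Pi$ on $\ell^p$ is at most $1+\la/2$;
\item[(b)] for $y\in Q$ and $e\in E$ there is $e'\in E$ with $e'(y)=e(y)$ and $\|e'\|_2\le6|e(y)|$.
\end{itemize}
Given such an $E$ and arbitrary $\om_0,h_0\in\cH$, consider the probability measure $\nu$ on $\om_0+E$ with density proportional to $e^{-H}$, where
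\[
H(\om)=\sum_yV(\om(y))-(h_0,\om).
\]
In this section $\av{\cdot}$ refers to $\nu$, and semicolons denote cumulants. Let $d$ be the gradient along $E$ and $d^*$ its adjoint in $L^2(\nu)$. On $E$ the Hessian of $H$ is
\[
A=\Pi V''=1-\Pi\bb,\qquad \la\le A\le1,
\]
where $\bb$ is multiplication by $I-V''(\om(y))$. Uniform convexity gives \cite{bl,bgl}
\be\label{A2}
\av{F;F}\le\la^{-1}\av{|dF|^2},\qquad \av{e^{F-\av F}}\le\exp\big[\sup|dF|^2/2\la\big].
\ee
The semigroup $e^{-td^*d}$ belongs to the diffusion on $\om_0+E$ with drift $-dH$ and noise $\sqrt2\,\mathsf{W}_t$, where $\mathsf W$ is a Brownian motion in $E$. For $j>0$ the operator $j(d^*d+j)^{-1}$ is therefore Markov and preserves $\nu$. By Jensen's inequality it is a contraction on $L^r(\nu;Y)$, for every $1\le r\le\infty$ and every finite dimensional normed space $Y$.

We recall the Helffer-Sj\"ostrand formula \cite{hs,ns}. For vector valued $\xi$ put
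\[
\cE(\xi)=\big\langle(\xi,V''\xi)+\|d\xi\|_{HS}^2\big\rangle,
\]
where $HS$ denotes the Hilbert-Schmidt norm.

\begin{lem}[Helffer-Sj\"ostrand]\label{L21}
Let $F$ be smooth with bounded derivatives of all positive orders. Then $d^*dU=F-\av F$ has a solution of the same class. The field $\xi_F=dU$ satisfies
\be\label{B2}
(d^*d+A)\xi_F=dF,\qquad \av{F;G}=\av{(\xi_F,dG)},
\ee
for $C^1$ functions $G$ with $dG$ of polynomial growth. Moreover
\be\label{C2}
\av{F;F}=\max_\xi\big[2\av{(dF,\xi)}-\cE(\xi)\big],
\ee
where $\xi$ ranges over the $E$ valued functions in $H^1(\nu)$.
\end{lem}

Here $U=\int_0^\infty e^{-td^*d}(F-\av F)\,dt$. Its regularity follows from the exponential decay of the derivatives of the stochastic flow with respect to the starting point.

\begin{theorem}\label{T21}
Let $E$ be admissible. Put $X_j=(h_j,\om)$ and $F=(h,\om)+(k,V'(\om))$, where $h_1,h_2,h,k\in\cH$. Then
\begin{gather}
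|\av{X_1;X_2;F}|\le CM_0\|h_1\|_p\|h_2\|_p(\|h\|_p+\|k\|_p),\label{D2}\\
\av{(h_1,\xi_{X_2});(h_1,\xi_{X_2})}\le C\|h_1\|_p^2\|h_2\|_p^2.\label{E2}
\end{gather}
If $\rho$ is a symmetric operator on $\cH$ which commutes with $\Pi$, then
\be\label{F2}
\av{\|d(\rho\,\xi_{X_1})\|_{HS}^2}\le C\|\rho\|_{\ell^2\to\ell^p}^2\|h_1\|_2^2.
\ee
\end{theorem}

The proof rests on a bound for $\xi_F$ and a bound for its derivative.

\begin{lem}\label{L22}
Let $\|\cdot\|$ be an $\ell^s$ norm or a weighted $\ell^2$ norm in which $\Pi$ has norm at most $1+\la/2$. Then
\[
\sup_\om\|\xi_F\|\le\sup_\om\|(d^*d+1)\xi_F\|\le\frac2\la\sup_\om\|dF\|.
\]
\end{lem}
\begin{proof}
The first inequality is the contraction property. For the second, write \eqref{B2} as $(d^*d+1)\xi_F=dF+\Pi\bb\,\xi_F$, and note that $\|\Pi\bb\|\le(1+\la/2)(1-\la)\le1-\la/2$.
\end{proof}

We regard $B\in E\otimes E$ as an operator on $\cH$ with $2\times2$ blocks $B(y,z)$, and write $B':B=\operatorname{tr}(B^TB')$. Define the norm
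\[
[B]_r=\sup_{T_1,T_2}\Big(\sum_y|(T_1BT_2^T)(y,y)|^r\Big)^{1/r},
\]
where $T_1,T_2$ range over the operators which are contractions on both $\ell^2$ and $\ell^p$, and blocks are measured in the Hilbert-Schmidt norm.

\begin{lem}\label{L23}
Let $F$ be as in Theorem \ref{T21}, and let $B(\om)\in E\otimes E$ be smooth and bounded together with its derivatives. For $(r,s)=(3/2,p)$ and for $(r,s)=(2,2)$,
\[
|\av{d\xi_F:B}|\le CM_0\av{[B]_r^r}^{1/r}(\|h\|_s+\|k\|_s).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{T21}]
H\"older's inequality and $p\le3$ give $[e\otimes e']_{3/2}\le\|e\|_p\|e'\|_p$. Applying \eqref{B2} twice, we find
\[
\av{X_1;X_2;F}=\av{(\xi_F,h_1);X_2}+\av{(\xi_F,h_2);X_1}=\av{d\xi_F:(\xi_{X_2}\otimes\Pi h_1+\xi_{X_1}\otimes\Pi h_2)}.
\]
Thus \eqref{D2} follows from Lemmas \ref{L22} and \ref{L23}.

Let $Y=(h_1,\xi_{X_2})$. Since $\|dY\|_p\le\|dY\|_2$, Lemma \ref{L23} gives
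\[
\av{|dY|^2}=\av{d\xi_{X_2}:(dY\otimes\Pi h_1)}\le C\av{|dY|^2}^{1/2}\|h_1\|_p\|h_2\|_p .
\]
Together with \eqref{A2} this proves \eqref{E2}.

Finally let $B'=\rho\,d\xi_{X_1}$ and $B=\rho B'$, so that $d\xi_{X_1}:B=\|B'\|_{HS}^2$. Each column of $T_1\rho B'T_2^T$ has $\ell^p$ norm at most $\|\rho\|_{\ell^2\to\ell^p}$ times the $\ell^2$ norm of the same column of $B'T_2^T$. Hence $[B]_2\le\|\rho\|_{\ell^2\to\ell^p}\|B'\|_{HS}$, and \eqref{F2} is the case $r=2$ of Lemma \ref{L23}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L23}]
Write $\xi=\xi_F$ and $\zeta=k-\xi$. Differentiation of \eqref{B2} shows that $(d^*d)\,d\xi+A\,d\xi+d\xi\,A$ is the bilinear form $\sum_yV'''(\om(y))[\zeta(y),\cdot,\cdot]$ on $E$. Let $\Psi$ solve
\[
d^*d\,\Psi+A\Psi+\Psi A=B.
\]
By the Feynman-Kac formula $\Psi$ is smooth and bounded together with its derivatives. The operator acting on $\Psi$ is self-adjoint, so
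\be\label{G2}
\av{d\xi:B}=\sum_y\big\langle V'''(\om(y))[\zeta(y),\Psi(y,y)]\big\rangle.
\ee
This is the analogue of the representation in \cite[\S2]{cs}.

Set $\Theta=(d^*d+2)\Psi=B+\Pi\bb\Psi+\Psi(\Pi\bb)^T$. The definition of $[\cdot]_r$ gives $[\Theta]_r\le[B]_r+(2-\la)[\Psi]_r$, and the contraction property gives $\av{[\Psi]_r^r}\le2^{-r}\av{[\Theta]_r^r}$. Consequently
\be\label{H2}
\Big(\sum_y\av{|\Theta(y,y)|^r}\Big)^{1/r}\le\av{[\Theta]_r^r}^{1/r}\le\frac2\la\av{[B]_r^r}^{1/r}.
\ee

We need two inequalities for scalar functions $G$. The first is
\be\label{I2}
\|G\|_{W^{1,u}(\nu)}\le C\|(d^*d+j)G\|_{L^u(\nu)},\qquad j=1,2,\quad 3/2\le u\le3.
\ee
Let $J_t$ be the derivative of the stochastic flow, which is a contraction on $E$ since $A\ge0$. The Bismut formula \cite{el} reads
\[
\pa_e\,e^{-td^*d}f=\frac1{\sqrt2\,t}\,\mathbf{E}\Big[f(\om_t)\int_0^t(J_\tau e,d\mathsf W_\tau)\Big].
\]
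The H\"older and Burkholder inequalities give $|d\,e^{-td^*d}f|\le Ct^{-1/2}(e^{-td^*d}|f|^u)^{1/u}$. Taking $L^u(\nu)$ norms and integrating against $e^{-jt}dt$ proves \eqref{I2}.

The second inequality is that, for a unit vector $e\in E$ and smooth bounded $f$,
\be\label{J2}
|\av{G\,\pa_ef}|\le2\|f\|_\infty\av{|G|+|\pa_eG|}.
\ee
Indeed, let $\psi=\pa_eH/\sqrt{1+(\pa_eH)^2}$. Then $|\psi|\le1$, $|\pa_e\psi|\le1$ and $|\pa_eH|\le\psi\,\pa_eH+1$. Therefore
\[
\av{|G||\pa_eH|}\le\av{\pa_e(|G|\psi)}+\av{|G|}\le\av{|\pa_eG|+2|G|}.
\]
Now \eqref{J2} follows from $\av{G\pa_ef}=\av{f(G\pa_eH-\pa_eG)}$.

The columns of $\Psi(y,y)$ lie in the subspace $\{e(y):e\in E\}$ of $\R^2$. Choose an orthonormal basis $v_i$ of this subspace, and use (b) to find $e_i\in E$ with $e_i(y)=v_i$ and $\|e_i\|_2\le6$. Then
\[
V'''(\om(y))[\zeta(y),\Psi(y,y)]=\sum_i\big(\pa_{e_i}V''(\om(y))\big)[\zeta(y),\Psi(y,y)^Tv_i].
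\]
By \eqref{J2} and $|V''|\le1$, the $y$th term of \eqref{G2} is at most
\[
C\|\zeta(y)\|_{W^{1,r'}(\nu)}\|\Psi(y,y)\|_{W^{1,r}(\nu)},\qquad 1/r+1/r'=1.
\]
The same bound with $CM$ in place of $C$ is immediate. We apply \eqref{I2} to $\xi(y)$ and $\Psi(y,y)$, and then H\"older's inequality in $y$, to obtain
\[
|\av{d\xi:B}|\le CM_0\Big(\|k\|_{r'}+\sup_\om\|(d^*d+1)\xi\|_{r'}\Big)\Big(\sum_y\av{|\Theta(y,y)|^r}\Big)^{1/r}.
\]
Since $s\le r'$ and $dF=\Pi(h+V''k)$, Lemma \ref{L22} and \eqref{H2} finish the proof.
\end{proof}

\section{Norm Inequalities for Gradient Projections}
Nothing in this section is random. Let $G$ and $G_Q$ satisfy $\na^*\na G=\del_0$ on $\Z^2$ and $\na^*\na G_Q=\del_0-|Q|^{-1}$ on $Q$, with $-G$ a multiple of the usual potential kernel. Both gradients are bounded by $C/(1+|y|)$; see \cite[\S3]{cs}. Hence, if $\sum_yf(y)=0$,
\be\label{A3}
(f,\phi)=(\na G_Q*f,\om),\qquad\|\na G_Q*f\|_p\le C\|f\|_1.
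\ee
For $z\in Q$ and $0\le\beta\le1$ put $w(y)=(1+|y-z|)^\beta$ and $\|h\|_w^2=\sum_yw(y)|h(y)|^2$.

\begin{proposition}\label{P31}
The orthogonal projections onto $E_Q$, and onto $\{(\na\phi,m\phi)\}\subset\ell^2(Q,\R^3)$, are bounded on $\ell^4$ uniformly in $Q$ and $m$. The first has norm at most $1+C\beta$ with respect to $\|\cdot\|_w$.
\end{proposition}
\begin{proof}
For $m>0$ the second projection is $(\na,m)(\na^*\na+m^2)^{-1}(\na,m)^*$. On $\Z^2$ the Marcinkiewicz multiplier theorem \cite{st} bounds it on $\ell^4$, uniformly in $m$. Periodizing its summable kernel does not increase the norm. Letting $m\to0$ gives the bound for $E_Q$. The weighted estimate is \cite[Proposition 3.1]{cs}, in the limit of zero mass.
\end{proof}

Now let $\la I\le\ba\le I$ and $c=\la^{-1/2}$, so that $|y|\le|y|_\ba\le c|y|$. For $z\in Q$ and $R_0\le R\le L/8$, where $R_0=R_0(\la)$ is large, define
\begin{gather*}
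I_{z,R}=\{|y-z|_\ba\le R+c\},\qquad O_{z,R}=Q\setminus\{|y-z|_\ba<2R-c\},\\
S_{z,R}=\{R<|y-z|_\ba<2R\}.
\end{gather*}
Let $E_{z,R}$ consist of the gradients of functions which are constant on $I_{z,R}$ and constant on $O_{z,R}$. These gradients are supported in $S_{z,R}$.

\begin{proposition}\label{P32}
There is $p_0\in(2,4]$, depending only on $\la$, such that the orthogonal projection onto $E_{z,R}$ has norm at most $C$ on $\ell^{p_0}$.
\end{proposition}
\begin{proof}
Let $\na u$ be the projection of $h$. We may assume that $h$ is supported in $S_{z,R}$. Consider a square $B$ of side $r$ with $C\le r\le R/C$, so that $4B$ meets at most one of $I_{z,R}$ and $O_{z,R}$. If $3B$ meets one of them, let $\bar u$ be the value of $u$ on that set. In this case $u=\bar u$ on a fixed fraction of $4B$, because the sets are the inside and the outside of ellipses of bounded eccentricity. Otherwise let $\bar u$ be the mean of $u$ over $4B$.

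Take a cutoff $\eta$ supported in $2B$ and equal to $1$ near $B$, with $|\na\eta|\le C/r$. Then $\na(\eta^2(u-\bar u))$ belongs to $E_{z,R}$, so it is orthogonal to $\na u-h$. This gives the Caccioppoli inequality
\[
\sum_B|\na u|^2\le Cr^{-2}\sum_{3B}|u-\bar u|^2+C\sum_{3B}|h|^2.
\]
For either choice of $\bar u$, the Sobolev-Poincar\'e inequality bounds $\|u-\bar u\|_{\ell^2(4B)}$ by $C\|\na u\|_{\ell^1(4B)}$. Extend $|\na u|$ and $|h|$ as constants on unit cells, and write $(\cdot)_B$ for an average. We obtain
\[
(|\na u|^2)_B^{1/2}\le C(|\na u|)_{8B}+C(|h|^2)_{8B}^{1/2}
\]
for all squares of side at most $R/C$, the inequality being trivial for squares of bounded side. By Gehring's lemma in the form of Giaquinta and Modica \cite[Chapter V]{gi}, this implies, for some $p_0>2$ and all squares of side $R/C$,
\[
(|\na u|^{p_0})_B^{1/p_0}\le C(|\na u|^2)_{8B}^{1/2}+C(|h|^{p_0})_{8B}^{1/p_0}.
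\]
Cover $S_{z,R}$ by boundedly many such squares and use $\|\na u\|_2\le\|h\|_2\le CR^{1-2/p_0}\|h\|_{p_0}$.
\end{proof}

All these projections have norm at most $1$ on $\ell^2$. By the Riesz-Thorin theorem we can fix $p\in(2,3]$, depending only on $\la$, so that all of them satisfy (a). We also fix $\beta>0$ with $C\beta\le\la/2$ in Proposition \ref{P31}.

To check (b), let $e=\na u$, and consider the triangle $\{y,y+\mathbf e_1,y+\mathbf e_2\}$. In the case of $E_{z,R}$ it meets at most one of $I_{z,R},O_{z,R}$, and if it does we let $\bar u$ be the value of $u$ there. In all other cases let $\bar u=u(y)$. Take for $e'$ the gradient of the function equal to $u-\bar u$ on the triangle and to $0$ elsewhere. Thus $E_Q$ and $E_{z,R}$ are admissible.

\section{The Two Point Function}
In this section we construct $\ba$ and prove \eqref{E1}. We work with $\nu=P_Q$ for large $L$, and allow complex valued functions. The translations $\tau_y\om=\om(\cdot+y)$ are isometries of $E_Q$ which preserve $P_Q$.

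The covariance operator $\Gamma$ of $\om$ is given by $\Gamma h=\av{\xi_{(h,\om)}}$, and \eqref{C2} shows that $1\le\Gamma\le1/\la$ on $E_Q$. For nonzero $\theta\in(2\pi/L)\Z^2\cap(-\pi,\pi]^2$ put $\epsilon_j=e^{i\theta_j}-1$ and $k_\theta=\na e^{i\theta\cdot y}=\epsilon\,e^{i\theta\cdot y}$. These fields diagonalize $\Gamma$, and we write the eigenvalue as $|\epsilon|^2/q(\theta)$.

\begin{theorem}\label{T41}
There is a symmetric matrix $\ba_Q$, with $\la I\le\ba_Q\le I$, such that
\be\label{A4}
|q(\theta)-\theta\cdot\ba_Q\theta|\le C|\theta|^{2+\ga/4}.
\ee
Define the sets of \S3 using $\ba_Q$, and put $\kappa_Q=1/(2\pi\sqrt{\det\ba_Q})$. Then for each $z,R$ there is a function $u(y,\om)$, equal to $1$ on $I_{z,R}$ and to $0$ on $O_{z,R}$, with
\be\label{B4}
\cE(\na u)\le(\kappa_Q\log2)^{-1}+CR^{-\ga/4}.
\ee
\end{theorem}

\begin{proof}
For functions of $\om$ write $\|\chi\|_H^2=\av{|\chi|^2+|d\chi|^2}$ and $\cD_j\chi=\chi\circ\tau_{\mathbf e_j}-\chi$. For $\C^2$ valued $\zeta$ put
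\[
N(\zeta)^2=\av{\bar\zeta\cdot V''(\om(0))\zeta+|d\zeta|^2},
\]
a norm equivalent to $\|\zeta\|_H$. For $0<\del\le1$ define a real symmetric matrix $\ba_\del$ by
\be\label{C4}
\bar v\cdot\ba_\del v=N_\del(v)^2=\min_{\av\chi=0}\big[N(v+\cD\chi)^2+\del^2\|\chi\|_H^2\big],\qquad v\in\C^2.
\ee
Jensen's inequality and the choice $\chi=0$ give $\la I\le\ba_\del\le I$. The minimizer is linear in $v$ and satisfies $\|\chi\|_H\le|v|/\del$.

Let $h=q|\epsilon|^{-2}k_\theta$ and $\xi=\xi_{(h,\om)}$. Then $\av\xi=k_\theta$, and uniqueness in \eqref{B2} gives $\xi(y)=e^{i\theta\cdot y}\xi(0)\circ\tau_y$. By \eqref{B2}, $\xi$ is orthogonal for the form $\cE$ to all gradient fields of mean zero. So it minimizes $\cE$ among gradient fields with mean $k_\theta$, and
\[
|Q|N(\xi(0))^2=\cE(\xi)=|Q|q(\theta).
\]
For $\av\chi=0$ consider the competitor $\xi^\chi=\na[e^{i\theta\cdot y}(1+\chi\circ\tau_y)]$. Its value at $0$ has components $\epsilon_j+\cD_j\chi+\epsilon_j\chi\circ\tau_{\mathbf e_j}$, so
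\be\label{D4}
N\big(\xi^\chi(0)-i\theta-\cD\chi\big)\le C|\theta|^2+C|\theta|\|\chi\|_H.
\ee
Taking for $\chi$ the minimizer in \eqref{C4} with $v=i\theta$, we get $\sqrt{q}\le N_\del(\theta)+C|\theta|^2/\del$.

For the opposite inequality suppose that $|\theta|\le\del$. Let $\rho$ be the operator which averages over a centered square of side $2\ell+1$, where $\ell=\lceil\del^{-1/2}\rceil$. Young's inequality gives $\|\rho\|_{\ell^2\to\ell^p}\le C\ell^{-\ga}$. Write $\xi-k_\theta=\na f$ and set $\chi=(f-\rho f)(0)$. This is a sum of $O(\ell)$ total weight of values of $\na f$. It therefore has mean zero and satisfies
\[
(f-\rho f)(y)=e^{i\theta\cdot y}\chi\circ\tau_y,\qquad\|\chi\|_H\le C\ell|\theta|.
\]
Thus $\xi-\xi^\chi=\rho(\xi-\av\xi)$. Since $\|h\|_2^2\le|Q||\theta|^2$, the estimates \eqref{F2} and \eqref{A2}, with translation invariance, give $N(\xi(0)-\xi^\chi(0))\le C\ell^{-\ga}|\theta|$. Using this $\chi$ in \eqref{C4} and \eqref{D4}, we find
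\[
N_\del(\theta)\le\sqrt q+C|\theta|(\ell^{-\ga}+\del\ell)\le\sqrt q+C|\theta|\del^{\ga/2}.
\]
We have shown that
\be\label{E4}
|q(\theta)-\theta\cdot\ba_\del\theta|\le C|\theta|^2\big(\del^{\ga/2}+|\theta|/\del\big),\qquad|\theta|\le\del\le1.
\ee
Define $\ba_Q$ to be $\ba_\del$ at $\del=L^{-1/2}$. Applying \eqref{E4} with $L\theta/2\pi=(1,0),(0,1),(1,1)$ gives
\be\label{F4}
|\ba_\del-\ba_Q|\le C\del^{\ga/2},\qquad L^{-1/2}\le\del\le1.
\ee
For $|\theta|\le1$ the choice $\del=|\theta|^{1/2}$ proves \eqref{A4}, and for $|\theta|>1$ it is trivial.

To prove \eqref{B4} let $\ve=R^{-1/4}$. Choose a smooth $\eta$, equal to $1$ on $(-\infty,\ve]$ and to $0$ on $[1-\ve,\infty)$, with $|\eta'|\le1+C\ve$ and $|\eta''|\le C/\ve$. Put $\psi(y)=\eta(\log_2(|y-z|_{\ba_Q}/R))$. Then $\na\psi$ vanishes on $I_{z,R}\cup O_{z,R}$, and $\|\na\na\psi\|_2\le CR^{-3/4}$. The continuum energy of $\log_2|y|_{\ba_Q}$ in the annulus is $2\pi\sqrt{\det\ba_Q}/\log2$. Comparison of the sum with the integral therefore gives
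\[
(\na\psi,\ba_Q\na\psi)\le(\kappa_Q\log2)^{-1}+C\ve.
\]
Let $\chi_j$ be the minimizer in \eqref{C4} for $v=\mathbf e_j$ and $\del=R^{-1/2}$, and set
\[
u(y)=\psi(y)+\sum_j\na_j\psi(y)\,\chi_j\circ\tau_y.
\]
This has the required values on $I_{z,R}$ and $O_{z,R}$, and
\[
\na_iu(y)=\na_i\psi(y)+\sum_j\na_j\psi(y)\,(\cD_i\chi_j)\circ\tau_y+\sum_j\na_i\na_j\psi(y)\,\chi_j\circ\tau_{y+\mathbf e_i}.
\]
Hence $\cE(\na u)^{1/2}\le(\na\psi,\ba_\del\na\psi)^{1/2}+C\del^{-1}R^{-3/4}$, and \eqref{B4} follows from \eqref{F4}.
\end{proof}

From now on $L\to\infty$ along a sequence for which $P_Q\to P$ and $\ba_Q$ converges. Its limit is the matrix $\ba$ of Theorem \ref{T2}.

\begin{proposition}\label{P41}
The estimate \eqref{E1} holds, with $|c_0|\le C$.
\end{proposition}
\begin{proof}
The function $|\epsilon|^2/q$ is the Fourier transform of $\Gamma_0(y)=\av{\om(y)\cdot\om(0)}$ and is bounded by $1/\la$. As a step function on $[-\pi,\pi]^2$ it therefore converges weak-$*$, and we denote the limit again by $|\epsilon|^2/q$. In the limit, \eqref{A4} gives $|1/q-1/(\theta\cdot\ba\theta)|\le C|\theta|^{-2+\ga/4}$ almost everywhere, and
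\[
\sigma^2(x)=\frac1{2\pi^2}\int_{[-\pi,\pi]^2}\frac{1-\cos\theta\cdot x}{q(\theta)}\,d\theta.
\]
Define $r(\theta)=1_{[-\pi,\pi]^2}/q-1_{\{\theta\cdot\ba\theta\le1\}}/(\theta\cdot\ba\theta)$, an integrable function on $\R^2$. In terms of the Bessel function $J_0$,
\[
\sigma^2(x)=2\kappa\int_0^{|x|_\ba}\frac{1-J_0(s)}s\,ds+\frac1{2\pi^2}\int(1-\cos\theta\cdot x)\,r(\theta)\,d\theta.
\]
The first term is $2\kappa\log|x|_\ba+{\rm const}+O(|x|^{-1/2})$. It remains to show that $|\hat r(x)|\le C|x|^{-\al}$.

Lemma \ref{L22} with the weight $w$ gives $\sum_y(1+|y|)^\beta\Gamma_0(y)^2\le C$. By Plancherel's theorem, translation by $\vartheta$ changes $|\epsilon|^2/q$ by at most $C|\vartheta|^{\beta/2}$ in $L^2$. Treating the disc $|\theta|\le\del$ separately, we get
\[
\|r(\cdot+\vartheta)-r\|_1\le C\del^{\ga/4}+C\del^{-3}|\vartheta|^{\beta/2},\qquad2|\vartheta|\le\del\le1.
\]
For $\vartheta=\pi x/|x|^2$ the left side is at least $2|\hat r(x)|$. Now take $\del=|\vartheta|^{\beta/8}$ for large $|x|$.
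\end{proof}

\section{The Complex Theory}
We first prove an upper bound with the sharp exponent. Convergence for real $\mu$ will then extend to complex $\mu$ by analyticity.

\begin{theorem}\label{T51}
Let $f=f_1+if_2$ be finitely supported on $\Z^2$, with $f_1,f_2$ real, $\sum_yf(y)=0$ and $\|f\|_1\le K$. Let $\mathcal Z$ be a set of at most $K$ points, each at distance at least $D\ge1$ from the other points of $\mathcal Z\cup\operatorname{supp}f$. Then
\[
|\av{e^{(f,\phi)}}|\le C_K\av{e^{(f_1,\phi)}}\exp\Big[-\frac\kappa2\log D\sum_{z\in\mathcal Z}f_2(z)^2\Big].
\]
\end{theorem}

\begin{proof}
It is enough to prove this on a large torus, with $\kappa_Q$ in place of $\kappa$. We use the annuli of Theorem \ref{T41}, with $z\in\mathcal Z$ and with $R$ a power of $2$ in $[R_0,D/4]$. The sets $S_{z,R}$ are pairwise disjoint.

\emph{One annulus.} For $e=\na u\in E_{z,R}$ let $J(e)$ be the value of $u$ on $I_{z,R}$ minus its value on $O_{z,R}$. Then $J(e)=(j,e)$, where $j$ is the restriction of $\na G(\cdot-z)$ to $S_{z,R}$. Note that $\|j\|_2\le C$ and $\|j\|_p\le CR^{-\ga}$. For $\om\in\cH$ and $s\in\R$ let $\nu_{\om,s}$ be the probability measure on $E_{z,R}$ proportional to
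\[
\exp\Big[-\sum_{y\in S_{z,R}}V(\om(y)+e(y))+sJ(e)\Big]\,de.
\]
Denote the variance of $J$ under this measure by $W(\om,s)$, and put $W_{z,R}(\om)=W(\om,0)$. We have $W\le C$ by \eqref{A2}. The derivative of $W$ in $s$ is $\av{J;J;J}$, and its derivative in a direction $k\in\cH$ is $-\av{J;J;(k,V'(\om+e))}$. So \eqref{D2} gives, for all $\om$ and $s$,
\be\label{A5}
|\pa_sW|\le CR^{-3\ga},\qquad|\pa_kW|\le CR^{-2\ga}\|k\|_p.
\ee
Let $\psi(t)$ be the characteristic function of $J-\av J$ under $\nu_{\om,s}$. By \eqref{B2},
\[
\psi'(t)=-t\av{(j,\xi_J)e^{it(J-\av J)}},\qquad\av{(j,\xi_J)}=W(\om,s).
\]
Hence \eqref{E2} gives $|\psi'+tW\psi|\le C|t|R^{-2\ga}$. Integrating this inequality and using \eqref{A5}, we obtain
\be\label{B5}
|\psi(t)|\le(1+C_KR^{-2\ga})\exp[-t^2W_{z,R}(\om)/2],\qquad|s|,|t|\le K.
\ee

Under $P_Q$, the quantity $W_{z,R}(\om)$ is the variance of $J$ conditional on the class of $\om$ modulo $E_{z,R}$. On each class apply \eqref{C2} with the test field $t\na u$, where $u$ is the function in \eqref{B4}. We have $J(\na u)=1$, and the gradient along $E_{z,R}$ is no larger than the gradient along $E_Q$. Averaging over the classes gives $\av{W_{z,R}}\ge2t-t^2\cE(\na u)$ for every $t$. Therefore
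\be\label{C5}
\av{W_{z,R}}\ge1/\cE(\na u)\ge\kappa_Q\log2-CR^{-\ga/4}.
\ee

\emph{All annuli.} Let $\av\cdot_s$ denote expectation for $P_Q$ tilted by $e^{s(f_1,\phi)}$. Write $\om=\om'+\sum e_{z,R}$, with $e_{z,R}\in E_{z,R}$ and $\om'$ orthogonal to all these spaces. Every point of $\operatorname{supp}f$ other than $z$ lies in $O_{z,R}$. Hence $(f,\phi)$ is the sum of a function of $\om'$ and of $\sum f(z)J(e_{z,R})$. Since the sets $S_{z,R}$ are disjoint, under $\av\cdot_1$ the $e_{z,R}$ are conditionally independent given $\om'$, with laws $\nu_{\om',f_1(z)}$. Also $W_{z,R}(\om')=W_{z,R}(\om)$. Multiplying the bounds \eqref{B5}, whose errors are summable over dyadic $R$, we get
\[
|\av{e^{i(f_2,\phi)}}_1|\le C_K\av{e^{-\mathcal W}}_1,\qquad\mathcal W=\frac12\sum_{z,R}f_2(z)^2W_{z,R}.
\]
By \eqref{A5} we have $|\pa_k\mathcal W|\le C_K\|k\|_p\le C_K\|k\|_2$. Thus \eqref{A2} gives $\av{e^{-\mathcal W}}_1\le C_K\exp[-\av{\mathcal W}_1]$. Next let $\xi$ be the field of Lemma \ref{L21} for the function $(f_1,\phi)$ and the measure $\av\cdot_s$. By Lemma \ref{L22} and \eqref{A3} we have $\|\xi\|_p\le C_K$, so
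\[
\Big|\frac d{ds}\av{\mathcal W}_s\Big|=|\av{(\xi,d\mathcal W)}_s|\le C_K.
\]
Finally, there are at least $\log_2D-C$ values of $R$, and \eqref{C5} yields
\[
\av{\mathcal W}_1\ge\av{\mathcal W}_0-C_K\ge\frac{\kappa_Q}2\log D\sum_{z\in\mathcal Z}f_2(z)^2-C_K.
\]
Since $\av{e^{(f,\phi)}}=\av{e^{(f_1,\phi)}}\av{e^{i(f_2,\phi)}}_1$, the theorem follows.
\end{proof}

For a real, finitely supported field $h$ on $\Z^2$ define
\[
\Phi(h)=\log\av{e^{(h,\om)}}-\tfrac12\av{(h,\om)^2}.
\]

\begin{lem}\label{L51}
With $w$ the weight of \S3, centered at any point,
\begin{gather}
|\Phi(h)-\Phi(h')|\le CM_0(\|h\|_p+\|h'\|_p)^2\|h-h'\|_p,\label{D5}\\
|\Phi(h+h')-\Phi(h)-\Phi(h')|\le C\|h\|_w\|h'\|_{1/w}.\label{E5}
\end{gather}
\end{lem}
\begin{proof}
We argue on the torus and pass to the limit. Write $X_h=(h,\om)$, and indicate a tilt by a subscript. The derivative of $\Phi$ at $h$ in the direction $k$ is $\int_0^1(1-s)\av{X_k;X_h;X_h}_{sh}\,ds$, so \eqref{D5} follows from \eqref{D2}. The expression on the left of \eqref{E5} is
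\[
\int_0^1\!\!\int_0^1\big[\av{X_h;X_{h'}}_{sh+s'h'}-\av{X_h;X_{h'}}_0\big]\,ds\,ds'.
\]
Each covariance has the form $\av{(\xi_{X_h},h')}$, and $\|\xi_{X_h}\|_w\le C\|h\|_w$ by Lemma \ref{L22}.
\end{proof}

By \eqref{D5}, $\Phi$ extends continuously to $\ell^p(\Z^2,\R^2)$. By \eqref{C1}, $(h,\om)$ extends continuously to $h\in\ell^2$, and the defining formula for $\Phi$ remains valid there. If $f$ is finitely supported with sum zero, then $(f,\phi)=(\na G*f,\om)$ almost surely. Indeed, choose a finitely supported $h$ with $\na^*h=f$. Then $h-\na G*f$ is a divergence free field in $\ell^2$. It is thus a limit of combinations of circulations around plaquettes, and these vanish on $\om$.

\begin{proof}[Proof of Theorem \ref{T1}]
The third derivative of $g$ is the third cumulant of $X$ in the measure tilted by $e^{\mu X}$. For $P_Q$ the bound follows from \eqref{D2} and \eqref{A3}, and it passes to the limit.

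For $m>0$ apply \S2 in $\ell^2(Q,\R^3)$, with $E=\{(\na\phi,m\phi)\}$ and the potential $V(z_1,z_2)+z_3^2/2$. Condition (a) holds by the choice of $p$. Condition (b) is not used for the bound $CM$. For the bound $C$ it is needed only for the first two components of $e'(y)$, since the third derivative of the potential does not involve $z_3$. In that form the construction of \S3 verifies it when $m\le1$. When $m>1$ we have $|dX|\le\sqrt2$, and \eqref{A2} bounds the third cumulant directly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We have already proved \eqref{E1}, and \eqref{F1} is the case $n=2$ of \eqref{G1}. For finitely supported complex $f$ with sum zero put
\[
v(f)=-\frac12\sum_{y,y'}f(y)f(y')\sigma^2(y-y'),\qquad F(f)=e^{-v(f)/2}\av{e^{(f,\phi)}}.
\]
For real $f$ the variance of $(f,\phi)$ is $v(f)$, so $F(f)=\exp\Phi(\na G*f)$. This is at most $C_K$ when $\|f\|_1\le K$. Since $\operatorname{Re}v(f)=v(f_1)-v(f_2)$, under the hypotheses of Theorem \ref{T51} we have
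\be\label{F5}
|F(f)|\le C_K\exp\Big[\frac12v(f_2)-\frac\kappa2\log D\sum_{z\in\mathcal Z}f_2(z)^2\Big].
\ee

For real $\mu$ define $Z(\mu)=\exp\Phi(\mu\na G)$. Let $\rho_D$ be the uniform probability distribution on the lattice points with $D\le|y|\le2D$. By \eqref{E1},
\[
v(\del_0-\rho_D)=\sum_y\rho_D(y)\sigma^2(y)-\frac12\sum_{y,y'}\rho_D(y)\rho_D(y')\sigma^2(y-y')=\kappa\log D+O(1).
\]
So \eqref{F5} with $\mathcal Z=\{0\}$ shows that the entire functions $\mu\mapsto F(\mu(\del_0-\rho_D))$ are bounded by $C_K$ on $|\mu|\le K$. For real $\mu$ they converge to $Z(\mu)$ as $D\to\infty$, by \eqref{D5}, because $\|\rho_D*\na G\|_p\to0$. By Vitali's theorem $Z$ extends to an entire function, with $|Z(\mu)|\le C_K$ for $|\mu|\le K$.

Now let $f=\sum_j\mu_j\del_{x_j}$. The left side of \eqref{G1} is $|F(f)-\prod_jZ(\mu_j)|$. By \eqref{E1} and $\sum_j\mu_j=0$,
\[
v(f_2)=\kappa\log D\sum_j(\operatorname{Im}\mu_j)^2+O_K(1).
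\]
Thus \eqref{F5} gives $|F(f)|\le C_K$. In particular we may assume $D\ge4$.

Suppose first that the $\mu_j$ are real. Let $h_j$ be the restriction of $\mu_j\na G(\cdot-x_j)$ to $|y-x_j|\le\sqrt D$. The part removed has $\ell^p$ norm at most $C_KD^{-\ga/2}$. For the weight $w$ centered at $x_j$, and $i\ne j$,
\[
\|h_j\|_w\le C_KD^{\beta/4},\qquad\|h_i\|_{1/w}\le C_KD^{-\beta/2}\sqrt{\log D}.
\]
Apply \eqref{D5} to remove the tails, and \eqref{E5} to split off one $h_j$ at a time. By translation invariance of $\Phi$,
\[
\Big|\Phi(\na G*f)-\sum_j\Phi(\mu_j\na G)\Big|\le C_KD^{-\al}.
\]
This proves \eqref{G1} for real $\mu_j$.

For complex $\mu_j$, replace $\mu_j$ by $\operatorname{Re}\mu_j+\zeta\operatorname{Im}\mu_j$. The difference in \eqref{G1} becomes an entire function of $\zeta$. It is bounded by $C_K$ on $|\zeta|\le2$ and by $C_KD^{-\al}$ on $[-2,2]$. The two constants theorem in the upper half disc bounds its value at $\zeta=i$ by $C_KD^{-\al\vartheta}$. Here $\vartheta>0$ is an absolute constant, the harmonic measure of the diameter seen from $i$. Replacing $\al$ by $\al\vartheta$ completes the proof.
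\end{proof}

\noindent\textbf{Remark:} By \eqref{D5}, $|\log Z(\mu)|\le CM_0|\mu|^3$ on $\R$. The two constants theorem then gives $|Z(\mu)-1|\le C_KM_0^\vartheta$ for $|\mu|\le K$. In particular $Z(i\pi)\ne0$ for the potential \eqref{I1} when $a$ is small and of either sign.

\begin{proof}[Proof of Theorem \ref{T3}]
We use the charge representation, as in \cite{frs}. By Bochner's theorem, $e^{-V(z)}=e^{-c|z|^2/2}\int e^{in\cdot z}\,\varpi(dn)$ for a finite positive measure $\varpi$. On the torus write $X=(h,\om)$ with $h\in E_Q$. Then $\|h\|_2^2\le C\log|x|$ for $|x|\ge2$. Gaussian integration gives
\[
\av{e^{itX}}={\rm const}\int\exp\Big[-\frac1{2c}\|\Pi n+th\|_2^2\Big]\prod_{y\in Q}\varpi(dn(y)),
\]
with a positive constant. Thus $e^{t^2\|h\|_2^2/2c}\av{e^{itX}}$ is the Laplace transform of a positive measure, and so is log-convex in $t$.

Let $F_x(t)=e^{t^2\sigma^2(x)/2}\av{e^{itX}}$. Letting $L\to\infty$ in the midpoint inequality for the log-convex function, we obtain
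\be\label{G5}
F_x(t)F_x(t+2s)\ge\exp[-Cs^2\log|x|/c]\,F_x(t+s)^2,\qquad s,t\in\R.
\ee
By \eqref{F1}, $F_x(t)=|Z(it)|^2+O(|x|^{-\al})$ locally uniformly in $t$. Suppose that $Z$ vanishes at $it$, necessarily to some finite order $k$, and take $s=(\log|x|)^{-1/2}$. The left side of \eqref{G5} is then $O(|x|^{-\al})$. For large $|x|$ the right side is at least a positive multiple of $(\log|x|)^{-2k}$. This is a contradiction.

For \eqref{I1} the function $\exp[a\cos z_1+a\cos z_2]$ is positive definite. The measure is invariant under the symmetries of $\Z^2$, so \eqref{E1} forces $\ba$ to be a multiple of the identity. The last assertion now follows from \eqref{H1}.
\end{proof}

\end{document}
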